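\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ci}{c_\infty}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\mathrm{dist}}

\title{The critical $p$-Laplace equation has entire nodal solutions exactly in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine when the problem
$$-\Delta_p u=|u|^{p^*-2}u,\qquad u\in D^{1,p}(\R^N),$$
with $1<p<N$ and $p^*:=\frac{Np}{N-p}$, has sign-changing solutions. If $N=2$ it has none. If $N\geq3$ it has infinitely many, and their energies are unbounded.
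\end{abstract}

\section{Introduction}

We study the sign-changing solutions to
\begin{equation}\label{prob}
-\Delta_p u=|u|^{p^*-2}u,\qquad u\in D^{1,p}(\R^N),
\end{equation}
where $\Delta_pu:=\mathrm{div}(|\nabla u|^{p-2}\nabla u)$, $1<p<N$ and $p^*:=\frac{Np}{N-p}$. Writing $|\cdot|_q$ for the norm in $L^q(\R^N)$ and $\|u\|:=|\nabla u|_p$, the energy of $u$ is
$$J(u):=\tfrac1p\|u\|^p-\tfrac1{p^*}|u|_{p^*}^{p^*}.$$

The solutions of one sign are known. Set $\gamma:=\frac{N-p}{p}$ and $\alpha:=\frac{N-p}{p-1}$. By \cite{dmms,s,v}, the nontrivial nonnegative solutions are the \emph{bubbles}
$$U_{\lambda,\xi}(x):=\lambda^{-\gamma}U\Big(\frac{x-\xi}{\lambda}\Big),\qquad U(x):=a_{N,p}\big(1+|x|^{\frac p{p-1}}\big)^{-\gamma},$$
with $\lambda>0$ and $\xi\in\R^N$. They satisfy $\|U\|^p=|U|_{p^*}^{p^*}=\Lambda:=S^{N/p}$, where $S$ is the best Sobolev constant, and their energy is $\ci:=\Lambda/N$. No radial solution changes sign \cite{fmw}.

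For $p=2$ and $N\geq3$, Ding \cite{di} obtained sign-changing solutions of unbounded energy from the conformal invariance of the equation. Del Pino, Musso, Pacard and Pistoia \cite{dmpp} constructed others, in which a ring of negative bubbles surrounds a positive one, by a Lyapunov-Schmidt reduction.

For $p\neq2$ the first sign-changing solutions are due to Clapp and Lopez Rios \cite{cl}. Extending the method of \cite{c}, they found $\lfloor N/4\rfloor$ of them when $N\geq4$. Clapp and Vicente-Ben\'itez \cite{cv} later found infinitely many in those dimensions. This method needs a group of isometries whose orbits are either points or infinite, and which carries a nontrivial sign. Such groups are not available when $N\leq3$. In the plane, Mercuri \cite{m1} recently proved unique continuation and described Palais-Smale sequences in terms of the solutions to \eqref{prob}, of any sign; see \cite{m2} for axially symmetric versions. To our knowledge, it was not known whether \eqref{prob} has a sign-changing solution when $N=2$, or when $N=3$ and $p\neq2$. The following result covers all $N$ and $p$.

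\begin{theorem}\label{thm:main}
Let $1<p<N$.
\begin{enumerate}
\item[$(a)$] If $N=2$, every nontrivial solution to \eqref{prob} is of the form $\pm U_{\lambda,\xi}$.
\item[$(b)$] If $N\geq3$, the problem \eqref{prob} has a sequence of nonradial sign-changing solutions $u_k$ with $J(u_k)\to\infty$.
\end{enumerate}
\end{theorem}

As the energies diverge, infinitely many of the $u_k$ are distinct modulo Euclidean motions and dilations. The new cases are $N=2$ and $N=3$. For $N\geq4$ we only add a short energy estimate to the existence theorem of \cite{cl}.

To prove $(a)$ we correct the stress tensor of a solution so that it becomes trace-free, as in \cite{ccj}. For positive solutions this is a multiple of the Obata-type tensor used in \cite{sz,cfr}, but it makes sense across the nodal set. In the plane it yields a bounded quasiregular map, which must be constant. The argument is modelled on Hopf's theorem on spheres of constant mean curvature and its extension in \cite{gm}.

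For $N=3$ our solutions contain a ring of $k$ negative bubbles, as in \cite{dmpp}, but we do not linearize the equation. In the spirit of \cite{df}, we switch off the negative part of the nonlinearity outside a thin torus. A blow-up analysis shows that the relevant solutions to the modified problem solve \eqref{prob}. We find them by adapting the topological argument of Bahri and Coron \cite{bc} to positive bubbles on the axis of the torus. These are parametrized by a half-plane, and the discriminant of their parameters replaces the cohomology class that in \cite{bc} comes from the domain.

Section \ref{sec:plane} treats the plane. In Section \ref{sec:penalized} we introduce the modified problem, and in Section \ref{sec:profile} we describe its Palais-Smale sequences. Theorem \ref{thm:main} is proved in Section \ref{sec:existence}. The appendix contains the known facts (F1)--(F6) that we use and a lemma on $p$-harmonic functions. Throughout, $u^\pm:=\max\{\pm u,0\}$, and we pass to subsequences without relabelling.

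\section{The planar problem}\label{sec:plane}

\begin{theorem}\label{thm:plane}
If $N=2$, a nontrivial solution to \eqref{prob} vanishes nowhere.
\end{theorem}

\begin{proof}
Let $u$ be a solution and $a:=|\nabla u|^{p-2}\nabla u$. By \cite{v}, $u\in\mathcal C^1(\R^2)$ and
\begin{equation}\label{eq:decay}
|u|\leq C(1+|x|)^{-\alpha},\qquad|\nabla u|\leq C(1+|x|)^{-\frac1{p-1}}.
\end{equation}
As $\Delta_pu$ is locally bounded, $a\in W^{1,2}_{\mathrm{loc}}$ by \cite[Theorem 2.1]{cm}; see also \cite{m2}. Since $p<2$, $\nabla u$ is a $\mathcal C^1$-function of $a$, so $u\in W^{2,2}_{\mathrm{loc}}$. We write $(Da)_{ij}:=\partial_ja_i$.

By (F2), the continuous symmetric matrix
$$\mathsf T:=a\otimes\nabla u-\big(\tfrac1p|\nabla u|^p-\tfrac1{p^*}|u|^{p^*}\big)\mathrm{Id}$$
is divergence-free. In the plane this means that the rows of $(\mathrm{tr}\,\mathsf T)\mathrm{Id}-\mathsf T$ are curl-free. So this matrix equals $DF_0$ for some $F_0\in\mathcal C^1(\R^2,\R^2)$. Define
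$$F:=F_0+\gamma ua\in W^{1,2}_{\mathrm{loc}}(\R^2,\R^2).$$
By \eqref{eq:decay}, $|DF_0|\leq C(1+|x|)^{-p/(p-1)}$, and hence $F$ is bounded. Since
$$\mathrm{div}\,F_0=\mathrm{tr}\,\mathsf T=-\gamma(|\nabla u|^p-|u|^{p^*})=-\gamma\,\mathrm{div}(ua),$$
the matrix $DF$ is trace-free. Moreover, for some scalar function $\ell$,
\begin{equation}\label{eq:DF}
DF=\gamma u\,Da-(1-\gamma)\,a\otimes\nabla u+\ell\,\mathrm{Id}.
\end{equation}

We claim that, almost everywhere,
\begin{equation}\label{eq:qr}
|DF|^2\leq-\tfrac2{p-1}\det DF.
\end{equation}
Almost everywhere on $\{\nabla u=0\}$ we have $Da=0$, so $DF$ is a trace-free multiple of the identity, and it vanishes. On $\{\nabla u\neq0\}$ set $n:=\nabla u/|\nabla u|$ and $A:=|\nabla u|^{p-2}(\mathrm{Id}+(p-2)n\otimes n)$. Then $Da=A\,D^2u$ and $(p-1)\,a\otimes\nabla u=A(\nabla u\otimes\nabla u)$. So, by \eqref{eq:DF}, $DF$ is the product of $A$ and a symmetric matrix. Therefore $DF=A^{1/2}BA^{-1/2}$ with $B$ symmetric and trace-free. The eigenvalues of $A$ have ratio $p-1$, so $(p-1)|DF|^2\leq|B|^2=-2\det B$. This proves \eqref{eq:qr}.

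For $\varphi\in\mathcal C_c^\infty(\R^2)$, integrating the Jacobian by parts gives
$$\int\varphi^2|DF|^2\leq-C\int\varphi^2\det DF\leq C|F|_\infty\int|\varphi||\nabla\varphi||DF|.$$
Thus $\int\varphi^2|DF|^2\leq C\int|\nabla\varphi|^2$, and logarithmic cut-off functions yield $DF=0$.

Let $O$ be a component of $\{u\neq0\}$. We may assume that $u>0$ in $O$. Set $v:=u^{-1/\gamma}$ and
$$Y:=|\nabla v|^{p-2}\nabla v=-\gamma^{1-p}u^{-\frac{1-\gamma}\gamma}a.$$
By \eqref{eq:DF}, $DY=g\,\mathrm{Id}$ in $O$ for some function $g$. Then $\partial_2g=\partial_1\partial_2Y_1=0$ and $\partial_1g=\partial_2\partial_1Y_2=0$ in the sense of distributions, so $g$ is constant. Hence, in $O$, the function $v$ is either affine or of the form $C_1+C_2|x-x_0|^{p/(p-1)}$. But $v\to\infty$ at every point of $\partial O$. Therefore $\partial O=\emptyset$, i.e., $O=\R^2$.
\end{proof}

\section{Symmetric solutions to a penalized problem}\label{sec:penalized}

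From here until the proof of Theorem \ref{thm:main} we take $N=3$. Note that $\gamma<\alpha$.

Let $R\geq4$, $k\in\{3,4,\dots,\infty\}$ and $\kappa:=\tan\frac\pi k$. We always assume that $\kappa R\leq\frac14$. Define
\begin{gather*}
\Omega:=\{x\in\R^3:|x_2|<1+\kappa x_1\},\qquad\Omega':=\{x\in\Omega:|x_1|,|x_3|<2R\},\\
Q:=\{\xi\in\R^3:\xi_2=0,\ |\xi_1|,|\xi_3|\leq R\},\qquad\varrho(x):=(x_1^2+x_3^2)^{1/2}.
\end{gather*}
Let $G$ be the group generated by the reflections in the plane $x_2=0$ and in the faces of $\Omega$. If $k<\infty$, then $\Omega$ is a wedge of angle $2\pi/k$, whose edge we call \emph{the axis}, and $G$ is dihedral of order $2k$. If $k=\infty$, then $\Omega$ is a slab, and $G$-invariant means even and $2$-periodic in $x_2$.

Let $T$ be the union of the $G$-images of $\{x\in\overline\Omega:|x_1|,|x_3|\leq R\}$, and let $\chi$ be its characteristic function. For $k<\infty$, $T$ is a polyhedral solid torus. We consider the equation
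\begin{equation}\label{pen}
-\Delta_pu=(u^+)^{p^*-1}-\chi(u^-)^{p^*-1},\qquad u\in X_k.
\end{equation}
For $k<\infty$, $X_k$ is the space of $G$-invariant functions in $D^{1,p}(\R^3)$. Averaging test functions over $G$, we see that the solutions are the critical points of
$$I(u):=\tfrac1p\|u\|^p-\int f(x,u),\qquad f(x,u):=\tfrac1{p^*}\big((u^+)^{p^*}+\chi(u^-)^{p^*}\big),$$
on $X_k$. We let $X_\infty$ be the set of $G$-invariant $u\in W^{1,p}_{\mathrm{loc}}(\R^3)$ such that $\nabla u\in L^p(\Omega)$, $u^+\in L^{p^*}(\Omega)$ and, if $p<2$, $u/(1+\varrho)\in L^p(\Omega)$. The quantity
$$d(u):=|u^+|_{L^{p^*}(\Omega)}+\inf_{\lambda>0,\ \xi\in Q}\big(\lambda+|u+U_{\lambda,\xi}|_{L^{p^*}(\Omega')}\big)$$
measures how far $u$ is from a ring of concentrated negative bubbles.

Let $u$ solve \eqref{pen}, let $X(x)=\beta x+e$ with $\beta\in\R$, $e\in\R^3$, and let $\varphi\in\mathcal C^1_c(\R^3)$. Testing (F2) with $\varphi X$ and the equation with $\beta\gamma\varphi u$, we get
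\begin{multline}\label{eq:poh}
\int\Big[|\nabla u|^{p-2}(\nabla u\cdot\nabla\varphi)(X\cdot\nabla u+\beta\gamma u)-\big(\tfrac1p|\nabla u|^p-f(x,u)\big)X\cdot\nabla\varphi\Big]\\
=\frac1{p^*}\int_{\partial T}\varphi\,(u^-)^{p^*}X\cdot\nu,
\end{multline}
where $\nu$ is the outer normal to $T$.

\begin{lemma}\label{lem:basic}
Let $u$ solve \eqref{pen}.
\begin{enumerate}
\item[$(a)$] Every bounded $G$-invariant $w$ with $0\leq w\leq u^-$ and $\nabla w\in L^p(\Omega)$ may be used as a test function, the integrals being taken over $\Omega$.
\item[$(b)$] If $O$ is a $G$-invariant open set disjoint from $T$ and $u^-\leq m$ on $\partial O$, with $m\geq0$, then $u^-\leq m$ in $O$.
\item[$(c)$] $\int_{\partial T\cap\Omega}(u^-)^{p^*}X\cdot\nu=0$ for $X=e_3$ and for $X=e_1+\kappa x$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(a)$: This is clear if $k<\infty$. If $k=\infty$ we test with $\varphi w$, where $\varphi=\varphi(\varrho)$ is a cut-off function increasing to $1$. We need $|w\nabla\varphi|_{L^p(\Omega)}\to0$. For $p\geq2$ we can arrange that $|\nabla\varphi|_{L^p(\Omega)}\to0$. For $p<2$ we use that $u/(1+\varrho)\in L^p(\Omega)$.

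$(b)$: Take $w:=\min\{(u^--m)^+,1\}$ in $O$ and $w:=0$ elsewhere. Then $\nabla w=0$, so $w=0$.

$(c)$: Both vector fields are $G$-equivariant. Let $\varphi\to1$ in \eqref{eq:poh}, integrating over one period if $k=\infty$.
\end{proof}

Let $F_\lambda$ be the $G$-invariant function that equals $(U_{\lambda,0}-U_{\lambda,0}(Re_1))^+$ in $\Omega$. It is supported in $T$.

\begin{lemma}\label{lem:ring}
There are $R_*,\lambda_*,c_1>0$ such that
$$\max_{t\geq0}I(-tF_\lambda)\leq k(\ci-c_1\lambda^\alpha)\qquad\text{if }R\geq R_*,\ \lambda\leq\lambda_*,\ k<\infty.$$
\end{lemma}

\begin{proof}
The ball $B_1(3e_2)$ lies outside $\Omega$, so $\int_\Omega|\nabla F_\lambda|^p\leq\Lambda-c\lambda^\alpha$ with $c>0$ independent of $R$. Also,
$$\int_\Omega F_\lambda^{p^*}\geq\int_{B_{1/2}}\big(U_{\lambda,0}^{p^*}-p^*U_{\lambda,0}(Re_1)U_{\lambda,0}^{p^*-1}\big)\geq\Lambda-C\lambda^{\frac3{p-1}}-CR^{-\alpha}\lambda^\alpha.$$
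The claim follows because $\frac3{p-1}>\alpha$ and $\max_tI(-tF_\lambda)=\frac13(\|F_\lambda\|/|F_\lambda|_{p^*})^3$.
\end{proof}

The next result shows that the penalization has no effect near a ring.

\begin{theorem}\label{thm:confine}
There are $R\geq R_*$, $\delta>0$ and $k_0$ with the following property. If $k_0\leq k\leq\infty$ and $u$ is a solution to \eqref{pen} with $d(u)\leq2\delta$, then $k<\infty$ and $u\geq0$ outside $T$. In particular, $u$ solves \eqref{prob}.
\end{theorem}

\begin{proof}
Otherwise, there are $R_n\to\infty$ and solutions $u_n\in X_{k_n}$ for which the conclusion fails, and we may take $d(u_n)+1/k_n$ as small as we wish in terms of $R_n$. Choose $(\lambda_n,\xi_n)$ almost realizing the infimum in $d(u_n)$, and translate $\xi_n$ to the origin. The orbit of the origin then converges to $Z:=2\mathbb Ze_2$. By (F1),
\begin{gather}
\lambda_n^\gamma u_n(\lambda_n\,\cdot)\to-U\quad\text{in }\mathcal C^1_{\mathrm{loc}}(\R^3),\label{eq:core}\\
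\sup\{|x|^\gamma|u_n(x)|:L_n\lambda_n\leq|x|\leq\tfrac14\}\to0\quad\text{whenever }L_n\to\infty.\label{eq:neck}
\end{gather}
Moreover, at the points of $\Omega\smallsetminus B_{1/4}$ within distance $R_n/2$ of $T$, $|u_n|$ is as small as we wish in terms of $R_n$.

\medskip
\textsc{Step 1.} \emph{Blow-up limits.}

Let $m_n>0$. We consider two kinds of sequences:
\begin{itemize}
\item $h_n:=u_n(s_n\,\cdot)/m_n$, with $s_n\to0$ and $s_n/\lambda_n\to\infty$, on $\R^3\smallsetminus\{0\}$;
\item $h_n:=u_n/m_n$ on $\R^3\smallsetminus Z$, in which case we read $s_n=1$ in the next paragraph.
\end{itemize}
In both cases $|\Delta_ph_n|\leq o(1)|h_n|^{p-1}$ locally uniformly. Suppose that $h_n$ is locally uniformly bounded below, and is bounded above at some points that stay in a compact set. Then, by (F1), $h_n$ converges in $\mathcal C^1_{\mathrm{loc}}$ to a $p$-harmonic function $h$.

Every such limit satisfies
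\begin{equation}\label{eq:P0}
\mathcal P(h,r):=\int_{\partial B_r}\Big(|\nabla h|^{p-2}\partial_rh\,(r\partial_rh+\gamma h)-\frac rp|\nabla h|^p\Big)=0\quad\text{for small }r>0.
\end{equation}
Indeed, near the origin $\partial T$ is contained in at most two orthogonal planes. Let $y_n$ be the point closest to $0$ which lies on all those planes whose distance to $0$ is $o(s_n)$. Apply \eqref{eq:poh} with $X=x-y_n$ and $\varphi=\varphi_0((x-y_n)/s_n)$, where $\varphi_0$ is radial, equals $1$ near $0$ and has small support. The right-hand side vanishes. After rescaling, the term with $f$ tends to $0$, and $y_n/s_n\to0$. As $\varphi_0$ is arbitrary, we obtain \eqref{eq:P0}.

For $0<s\leq\frac14$ set
$$m_n(s):=\sup\{u_n^-(x):x\in\Omega,\ |x|\geq s\}.$$
This function is continuous and nonincreasing. By Lemma \ref{lem:basic}$(b)$, the supremum is attained in $(T\cap\overline\Omega)\cup\partial B_s$. We claim the following.
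\begin{itemize}
\item[$(*)$] Let $s_n\to s>0$ and $m_n(s_n)>0$, and let $h_n:=u_n/m_n(s_n)$ be locally uniformly bounded below in $\R^3\smallsetminus Z$. Then $h_n$ converges to a limit $h$ as above, $h\geq-1$ on $\{\dist(x,Z)\geq s\}$, and equality holds somewhere in this set. If, moreover, $h^-=o(|x|^{-\alpha})$ at $0$, then $h\equiv-1$.
\end{itemize}
The first assertion is clear if the points $x_n$ where $m_n(s_n)$ is attained stay bounded. If they do not, we join $x_n$ to $e_1$ by a chain of $O(R_n)$ balls of radius $\frac18$, away from the orbit of $0$. On these balls the function $w_n:=h_n+1$ is nonnegative and $|\Delta_pw_n|\leq C|u_n|^{p^*-p}(w_n^{p-1}+1)$. As $w_n(x_n)=0$ and $|u_n|$ is small in terms of $R_n$, Harnack's inequality gives $h_n(e_1)\to-1$. This proves the first assertion. If $h^-=o(|x|^{-\alpha})$, comparison with $-1-\eps|x|^{-\alpha}$ gives $h\geq-1$ everywhere. So $h\equiv-1$ by the strong maximum principle.

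\medskip
\textsc{Step 2.} \emph{There is $t>0$ such that $u_n<0$ in $B_t$ for large $n$.}

Let $t_n\leq\frac14$ be the largest radius such that $u_n<0$ in $B_{t_n}$. By \eqref{eq:core}, $t_n/\lambda_n\to\infty$. Assume that $t_n\to0$, and let $s_n$ maximize $s^\gamma m_n(s)$ on $[\frac{t_n}2,\frac14]$.

If $s_n\to s>0$, then $(*)$ applies and $h^-\leq C|x|^{-\gamma}$ near $0$, so $h\equiv-1$. Hence $u_n<0$ on $\partial B_{1/4}$. Testing the equation with the restriction of $u_n^+$ to $B_{1/4}$, whose $L^{p^*}$-norm is small, we find that $u_n\leq0$ in $B_{1/4}$. By the strong maximum principle $t_n=\frac14$, a contradiction.

If $s_n\to0$, let $h_n:=u_n(s_n\,\cdot)/m_n(s_n)$ and $\tau:=\lim t_n/s_n\in[0,2]$. The choice of $s_n$ gives
$$\min_{|x|=1}h_n=-1\qquad\text{and}\qquad h_n^-\leq|x|^{-\gamma}\quad\text{for }\tfrac{t_n}{2s_n}\leq|x|\leq\tfrac1{4s_n}.$$
If $\tau>0$, Harnack's inequality for $-h_n$ gives local bounds in $B_\tau\smallsetminus\{0\}$ as well. So $h_n\to h$, with $h^-\not\equiv0$ and $h^-\to0$ at infinity. We cannot have $h^-=o(|x|^{-\alpha})$ at $0$, because comparison with $\eps|x|^{-\alpha}+\eps$ would give $h^-\equiv0$. Hence $\tau>0$, and $-h$ is nonnegative and unbounded near $0$. By (F5), $-h=A|x|^{-\alpha}+b$ with $A>0$ and $b$ bounded near $0$. Comparison with $(A+\eps)|x|^{-\alpha}+\eps$ gives $b\leq0$. So $b\equiv0$, by \eqref{eq:P0} and Lemma \ref{lem:pole}. This is impossible, as $h$ has a zero on $\partial B_\tau$.

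\medskip
\textsc{Step 3.} \emph{The function $u_n$ is positive on a tube of fixed size around $Z$.}

Let $h_n:=u_n/m_n(t/2)$. By Harnack's inequality in $B_t\smallsetminus\{0\}$, $(*)$ applies. The limit $h$ is $2$-periodic in $x_2$, and $h\leq0$ near $0$.

Suppose that $h$ is bounded near $0$. Then $h\equiv-1$. Let $r_n$ minimize $q_n(r):=r^\gamma\max_{|x|=r}u_n^-$ on $[\lambda_n,\frac t2]$. By \eqref{eq:core} and \eqref{eq:neck}, $r_n/\lambda_n\to\infty$. Since $q_n(r)/m_n(t/2)\to r^\gamma$ locally uniformly in $(0,\frac t2]$, we have $r_n\to0$. By Step 1, the positive functions $-u_n(r_n\,\cdot)/\max_{|x|=r_n}u_n^-$ converge to a $p$-harmonic function $g\geq0$ on $\R^3\smallsetminus\{0\}$ which satisfies \eqref{eq:P0} and
$$\max_{|x|=r}g\geq r^{-\gamma}\qquad\text{for all }r>0.$$
So $g=A|x|^{-\alpha}+b$ as in (F5). Comparison with $(A-\eps)|x|^{-\alpha}-\eps$ gives $b\geq0$, and Lemma \ref{lem:pole} gives $b\equiv0$. As $\alpha>\gamma$, this is a contradiction for large $r$.

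Thus $-h=A|x|^{-\alpha}+b$ with $A>0$, and $h\to-\infty$ at every point of $Z$. If $h\leq0$ everywhere, the same comparison and Lemma \ref{lem:pole} give $b\equiv0$, contradicting periodicity. So $h$ is positive somewhere.

Let $\ell:=\liminf_{\varrho\to\infty}h\in[-1,\infty]$. If $\ell<\infty$, we apply Harnack's inequality to $h-\ell+\eps$ on the cylinders $\{\varrho=L\}$. By periodicity, the constant does not depend on $L\geq2$. So $\max_{\varrho=L_j}h\to\ell$ for some $L_j\to\infty$, and the maximum principle gives $h\leq\ell$ everywhere. In either case $\ell>0$. Hence there is $\varrho_0>1$ such that, for large $n$,
$$u_n>0\quad\text{on }\Sigma:=\{x\in\overline\Omega:\max\{|x_1|,|x_3|\}=\varrho_0\}.$$

\medskip
\textsc{Step 4.} \emph{We have $u_n\geq0$ outside $T$.}

Let $w$ be the $G$-invariant function on $\R^3$ that, in $\Omega$, equals $u_n^-$ outside $\Sigma$ and $0$ inside. By Lemma \ref{lem:basic} and the Sobolev-Poincar\'e inequality in $\Omega'$,
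$$\int_\Omega|\nabla w|^p=\int_{\Omega\cap T}w^{p^*}\leq C(R_n)\Big(\int_{\Omega\cap T}w^{p^*}\Big)^{p/3}\int_\Omega|\nabla w|^p.$$
As $\int_{\Omega\cap T}w^{p^*}$ is small in terms of $R_n$, we get $w=0$. Since $R_n>\varrho_0$, the support of $u_n^-$ meets at most one face in each of the two pairs of opposite faces of $\partial T\cap\Omega$. Lemma \ref{lem:basic}$(c)$ with $X=e_3$ shows that $u_n^-=0$ on the faces normal to $e_3$. In the original coordinates, $X=e_1+\kappa x$ satisfies $X\cdot\nu=\kappa R\pm1\neq0$ on the other two faces, so $u_n^-=0$ there too. Now apply Lemma \ref{lem:basic}$(b)$.

\medskip
\textsc{Step 5.} \emph{We have $k_n<\infty$.}

Assume that $k_n=\infty$. Then $u_n$ is a periodic solution to $-\Delta_pu=|u|^{p^*-2}u$ which is nonnegative outside $\Sigma$.

If $p\geq2$, there is a $p$-harmonic function $\vartheta(\varrho)$ on $\{\varrho>1\}$ which is positive and tends to infinity. Comparison with $\min_\Sigma u_n-\eps\vartheta$ gives $u_n\geq\min_\Sigma u_n>0$ outside $\Sigma$. This contradicts $u_n^+\in L^{p^*}(\Omega)$.

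Let $p<2$. By (F1) applied to $u_n^+$, the maximum $M_n>0$ of $u_n$ is attained and $M_n\to0$. The functions $v_n:=u_n(M_n^{-1/\gamma}\,\cdot)/M_n$ solve the same equation and have maximum $1$. Their period tends to $0$, and they are nonnegative outside a cylinder $\{\varrho\leq o(1)\}$. Since $-\Delta_pv_n\leq1$, comparison gives $v_n\leq\max_{\varrho=r}v_n+Cr^{p/(p-1)}$ on $\{\varrho\leq r\}$. Hence there are $r>0$ and points $y_n$ with $\varrho(y_n)\geq r$ and $v_n(y_n)\geq\frac12$. The functions $v_n(y_n+\cdot)$ converge to a function $v$ of $(x_1,x_3)$. It is a nontrivial bounded nonnegative solution to $-\Delta_pv=v^{p^*-1}$ in $\R^2$ minus at most one point. A point has zero $p$-capacity, so it is removable. As $p^*=\frac{3p}{3-p}<\frac{2p}{2-p}$, this contradicts (F6).

Steps 4 and 5 contradict the choice of $u_n$.
\end{proof}

\section{The limit profile of a symmetric Palais-Smale sequence}\label{sec:profile}

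We fix $R$, $\delta$ and $k_0$ as in Theorem \ref{thm:confine}, decreasing $\delta$ so that $3\delta<\Lambda^{1/p^*}$. From now on $k_0\leq k<\infty$ unless otherwise stated, and
$$\Phi:=I-k\ci.$$

\begin{lemma}\label{lem:alternative}
Let $u_n\in X_{k_n}$ satisfy $d(u_n)\leq2\delta$, $I(u_n)\leq Ck_n$ and $\|I'(u_n)\|=o(k_n^{1-1/p})$, where $k_n\to k\leq\infty$. Then, up to a subsequence, one of the following holds:
\begin{enumerate}
\item[\emph{(I)}] $k<\infty$, and $u_n$ converges weakly to a solution $u$ to \eqref{pen} with $d(u)\leq2\delta$;
\item[\emph{(II)}] there are $\lambda_n\to0$ and $\xi_n\in Q$ such that $\dist(\xi_n,\partial T)/\lambda_n\to\infty$ and $\lambda_n^\gamma u_n(\xi_n+\lambda_n\,\cdot)\rightharpoonup-U$ weakly in $W^{1,p}_{\mathrm{loc}}(\R^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
From
\begin{equation}\label{eq:bounded}
\tfrac13\|u_n\|^p=I(u_n)-\tfrac1{p^*}I'(u_n)u_n
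\end{equation}
we see that $\int_\Omega|\nabla u_n|^p$ is bounded. If $\varphi$ is supported in a fixed ball, its average over $G$ has norm at most $Ck_n^{1/p-1}\|\varphi\|$. So $u_n$ solves \eqref{pen} up to an error which tends to $0$ in the dual norm on every ball. Choose $(\lambda_n,\xi_n)$ realizing the infimum in $d(u_n)$ up to $o(1)$.

Suppose that $\lambda_n\to\lambda>0$. By (F3), $u_n$ converges weakly in $W^{1,p}_{\mathrm{loc}}$ to a function $u$ which solves the equation in \eqref{pen}, and $d(u)\leq2\delta$ by Fatou's lemma. We check that $u\in X_k$. The only point to verify is the condition for $k=\infty$ and $p<2$. Let $\mathcal S_n$ be the circle through $0$ around the axis. For $p<2$, Hardy's inequality $\int|u_n|^p\dist(x,\mathcal S_n)^{-p}\leq C\|u_n\|^p$ holds, with $C$ independent of $n$ by scaling. Dividing by $k_n$ and using Fatou's lemma, we get $u/(1+\varrho)\in L^p(\Omega)$. Theorem \ref{thm:confine} now gives (I).

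Suppose that $\lambda_n\to0$. The rescaled functions converge weakly to some $W\in D^{1,p}(\R^3)$ with $|W+U|_{p^*}\leq2\delta$. It solves the equation in \eqref{pen} with $T$ replaced by a set $H$ which is $\R^3$, a half-space or a quarter-space. As $\|W^+\|^p=|W^+|_{p^*}^{p^*}<\Lambda$, we have $W^+=0$. Since $W\neq0$, the strong maximum principle gives $W<0$. If $H\neq\R^3$, we take $e$ with $e\cdot\nu>0$ on $\partial H$, and \eqref{eq:poh} gives $\int_{\partial H}|W|^{p^*}e\cdot\nu=0$, which is absurd. So $H=\R^3$, and $-W$ is a bubble which is even in $x_2$. Adjusting $(\lambda_n,\xi_n)$, we obtain (II).
\end{proof}

\begin{lemma}\label{lem:wall}
Let $k_n\to\infty$, and let $u_n\in X_{k_n}$ satisfy $d(u_n)\leq2\delta$, $\Phi(u_n)\leq C$ and $\|I'(u_n)\|\leq1$. Then $d(u_n)\to0$ and $I(u_n)/k_n\to\ci$.
\end{lemma}

\begin{proof}
By \eqref{eq:bounded},
$$p^*\int_\Omega f(x,u_n)+o(1)=\int_\Omega|\nabla u_n|^p\leq\Lambda+o(1).$$
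Alternative (II) holds, and the profile $-U$ contributes $\Lambda$ to each of these integrals. So both tend to $\Lambda$, and the weak convergence is strong. That is, $v_n:=u_n+U_{\lambda_n,\xi_n}$ satisfies $\nabla v_n\to0$ in $L^p(\Omega)$ and $v_n\to0$ in $L^{p^*}(\Omega\cap T)$, and $u_n^+\to0$ in $L^{p^*}(\Omega)$. By the Sobolev-Poincar\'e inequality, $v_n\to0$ in $L^{p^*}(\Omega')$.
\end{proof}

Let $\mathbb H:=\{\zeta\in\C:\mathrm{Im}\,\zeta>0\}$, with its hyperbolic distance $d_{\mathbb H}$. The bubbles centered on the axis are
$$V_\zeta:=U_{\lambda/\kappa,\,(-1/\kappa,\,0,\,z/\kappa)},\qquad\zeta=z+\ii\lambda\in\mathbb H.$$
We say that $\{\zeta_1,\dots,\zeta_m\}\subset\mathbb H$ is \emph{$\eta$-admissible} for $u\in X_k$ if $d_{\mathbb H}(\zeta_j,\zeta_l)>1/\eta$ for $j\neq l$ and
$$\Big|u-\sum_{j=1}^mV_{\zeta_j}+\sum_{\xi'\in G\xi}U_{\lambda,\xi'}\Big|_{p^*}<\eta\qquad\text{for some }\lambda<\eta\text{ and }\xi\in Q.$$
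Let $K_{m,\eta}$ be the open set of those $u\in X_k$ which have an $\eta$-admissible set of $m$ points.

\begin{theorem}\label{thm:profile}
Given $M$, the following holds for every large enough $k$. Let $u_n\in X_k$ satisfy
$$d(u_n)\leq2\delta,\qquad\Phi(u_n)\to a\in(0,(M+1)\ci],\qquad I'(u_n)\to0.$$
Then one of the following holds:
\begin{enumerate}
\item[\emph{(I)}] $I$ has a critical point $u\in X_k$ with $d(u)\leq2\delta$ and $\Phi(u)\leq a$;
\item[\emph{(II)}] $a=m\ci$ for an integer $m\geq1$, and a subsequence of $(u_n)$ lies eventually in $K_{m,\eta}$ for every $\eta>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
First we note that
\begin{equation}\label{eq:sobolev}
\sup\Big\{\int\chi|v|^{p^*}:v\in X_k,\ \|v\|=1\Big\}\to0\qquad\text{as }k\to\infty.
\end{equation}
Indeed, in the coordinates $y:=\kappa x+e_1$ the torus $T$ shrinks to the unit circle. Any limit of the measures $|v_k|^{p^*}$ is rotationally invariant and, by \cite[Lemma I.1]{li}, it is absolutely continuous up to atoms. So it vanishes on that circle.

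Alternative (I) of Lemma \ref{lem:alternative} gives (I), so assume that its alternative (II) holds. We apply (F4) to $(u_n)$. By (F3), each profile $W$ solves the equation in \eqref{pen} with $\chi$ replaced by some function with values in $[0,1]$. Hence $\|W\|^p\geq\Lambda$, and there are finitely many profiles. Among them are $k$ copies of $-U$, located at the points of $G\xi_n$. As $\|u_n\|^p\to k\Lambda+3a$, the others satisfy $\sum\|W\|^p\leq(M+1)\Lambda$.

Let $W$ be one of these other profiles, and let $k>M+1$. If the distance from its center to the axis were unbounded relative to its scale, rotation would produce $k$ such profiles. So we may take its center on the axis, and then $W$ is symmetric. If the center and scale stay in a compact set, then, after a fixed rescaling, $W$ solves \eqref{pen}. Thus $\|W^-\|^p=\int\chi(W^-)^{p^*}$, and \eqref{eq:sobolev} gives $W^-=0$ for large $k$. Otherwise, the rescalings of $\chi$ tend to $0$ a.e., and again $W^-=0$. In both cases $W$ is a bubble centered on the axis.

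If there are $m$ of these bubbles, (F4) shows that $u_n\in K_{m,\eta}$ eventually. Finally, $3(k\ci+a)=\lim p^*\int f(x,u_n)=(k+m)\Lambda$.
\end{proof}

We also need a sharp lower bound near a single positive bubble.

\begin{lemma}\label{lem:lower}
For each $k$ there is $\eta>0$ with the following property. If $\{\zeta\}$ is $\eta$-admissible for $u\in X_k$, $d_{\mathbb H}(\zeta,\ii)\leq1$, $\int(u^+)^{p^*}=\Lambda$ and $\int\chi(u^-)^{p^*}=k\Lambda$, then $\Phi(u)\geq\ci$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta_n\to0$ and functions $u_n$ as in the statement with $\|u_n\|^p<(k+1)\Lambda$. This says that $\mathcal D(u_n)<0$, where
$$\mathcal D(v):=\|v\|^p-S|v^+|_{p^*}^p-Sk^{p/3}\Big(\int\chi(v^-)^{p^*}\Big)^{p/p^*}.$$
We have $u_n\rightharpoonup V=V_\zeta$ for some $\zeta$, and the negative bubbles concentrate on an orbit $G\xi$. Let $\beta>0$ be small. Choose $r<\frac18$ such that $\int(|\nabla V|^p+V^{p^*})<\beta$ on $\bigcup_{\xi'\in G\xi}B_{2r}(\xi')$. Let $\mathcal A$ be the union of the $k$ annuli $\{r<|x-\xi'|<2r\}$. Lower semicontinuity of the norm, in the inner balls and outside the outer ones, gives $\int_{\mathcal A}|\nabla u_n|^p<\beta$ for large $n$.

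We minimize $\mathcal D$ on
$$\Big\{v\in X_k:v-u_n\in D^{1,p}_0(\mathcal A),\ \int_{\mathcal A}|\nabla v|^p\leq\beta\Big\}.$$
On this set $|v-u_n|_{p^*}\leq C\beta^{1/p}$, so the two masses in $\mathcal D$ stay close to $\Lambda$ and $k\Lambda$. Suppose that a minimizing sequence loses $L^{p^*}$-mass $\omega$ in the weak limit. Then $\omega\leq C\beta^{p^*/p}$. By \cite[Lemma I.1]{li} the first term of $\mathcal D$ drops by at least $S\omega^{p/p^*}$, while the others change by at most $C\omega$. Hence, for small $\beta$, there is a minimizer $v_n$, and $\mathcal D(v_n)<0$.

The Lagrange multiplier of the constraint is nonnegative, so
$$-\Delta_pv_n=a_n(v_n^+)^{p^*-1}-b_n\chi(v_n^-)^{p^*-1}\quad\text{in }\mathcal A,\qquad a_n,b_n\in[0,2].$$
By (F1), $v_n\to v$ in $\mathcal C^1_{\mathrm{loc}}(\mathcal A)$, where $v-V\in D_0^{1,p}(\mathcal A)$. Testing with $v^-$, whose norm is small, gives $v^-=0$. By the strong maximum principle, $v>0$ in $\mathcal A$.

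So, for large $n$, $v_n>0$ on the spheres $|x-\xi'|=\frac32r$. These spheres split $v_n^-$ into $k$ congruent pieces, each of $L^{p^*}$-mass $\omega_1\geq\Lambda/2$, and an outer piece of mass $\omega_2\leq\omega_1$. By Sobolev's inequality and concavity,
$$\|v_n^-\|^p\geq S\big(k\omega_1^{p/p^*}+\omega_2^{p/p^*}\big)\geq Sk\Big(\omega_1+\frac{\omega_2}k\Big)^{p/p^*}=Sk^{p/3}|v_n^-|_{p^*}^p.$$
As $\|v_n^+\|^p\geq S|v_n^+|_{p^*}^p$, we get $\mathcal D(v_n)\geq0$, a contradiction.
\end{proof}

\section{Entire nodal solutions}\label{sec:existence}

\begin{theorem}\label{thm:existence}
Let $N=3$ and $1<p<3$. There is $M$ such that, for every large $k$, the problem \eqref{prob} has a sign-changing solution $u_k\in X_k$ which is nonnegative outside $T$ and satisfies
$$J(u_k)\leq(k+M+1)\ci,\qquad J(u_k)/k\to\ci\quad\text{as }k\to\infty.$$
\end{theorem}

We first construct the positive part of our test functions. We use the coordinates $y=\kappa x+e_1$, in which $V_{z+\ii\lambda}$ becomes $U_{\lambda,ze_3}$. By scale invariance, the constants in this construction do not depend on $k$.

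Fix a smooth axially symmetric function $\psi$ with $0\leq\psi\leq1$. We take $\psi=0$ within distance $\frac14$ of the unit circle in the plane $y_3=0$, and $\psi=1$ beyond distance $\frac12$. For large $k$, $\psi$ vanishes on $T$. Let $\psi_s$ equal $1$ for $s\leq1$, equal $\psi$ for $s\geq2$, and be affine in $s\in[1,2]$.

For small $\mu>0$ put $L:=\mu^{-\alpha/2}$ and consider the rectangle
$$\{z+\ii\lambda:|z|\leq L,\ \mu\leq\lambda\leq L\}\subset\mathbb H.$$
For $\omega\in\mathbb S^1$, let $\ell_\mu(\omega)$ be the point where the ray from $\ii$ in the direction $\omega$ meets its boundary.

Given $a\in\C^m$, let $z_1,\dots,z_m$ be the roots of $z^m+a_1z^{m-1}+\dots+a_m$, and put $s=s(a):=(\sum|z_j|^p)^{1/p}$. For the nonzero roots set
$$\omega_j:=\frac{z_j}{|z_j|},\qquad\theta_j:=\frac{|z_j|^p}{s^p},\qquad\zeta_j:=\ii+\min\{s,1\}\,(\ell_\mu(\omega_j)-\ii).$$
Define
$$b_\mu(a):=\psi_s\Big(\sum_{z_j\neq0}\theta_jV_{\zeta_j}^p\Big)^{1/p},\qquad b_\mu(0):=V_\ii.$$
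If $m=1$ and $a=0$ we put $\zeta_1:=\ii$. The definition is compatible with the inclusion $\C^{m-1}=\{a_m=0\}\subset\C^m$.

For nonnegative functions, H\"older's inequality gives the convexity estimate $|\nabla(\sum v_j^p)^{1/p}|^p\leq\sum|\nabla v_j|^p$ of \cite{ds}. By dominated convergence, $b_\mu(a)\in X_k$ is continuous in $(\mu,a)$. It also follows that
\begin{equation}\label{eq:sub}
J\Big(\big(\textstyle\sum v_j^p\big)^{1/p}\Big)\leq\sum J(v_j).
\end{equation}
Write $E(v):=\max_{\tau\geq0}J(\tau v)=\frac13(\|v\|/|v|_{p^*})^3$.

\begin{lemma}\label{lem:test}
There are $\mu_0,C_0>0$ and a function $\omega(\mu)\leq\ci/4$, with $\omega(\mu)\to0$ as $\mu\to0$, all independent of $m$, such that the following hold for $\mu\leq\mu_0$.
\begin{enumerate}
\item[$(a)$] $E(b_\mu(a))\leq m\ci+\omega(\mu)$ for all $a\in\C^m$.
\item[$(b)$] $E(b_{\mu_0}(a))\leq C_0$ for all $a\in\C^m$.
\item[$(c)$] Let $m$ be fixed. If $\mu\to0$, $\tau\geq0$ stays bounded and $J(\tau b_\mu(a))\geq m\ci-o(1)$, then $d_{\mathbb H}(\zeta_j,\zeta_l)\to\infty$ for $j\neq l$, and $|\tau b_\mu(a)-\sum_{j=1}^mV_{\zeta_j}|_{p^*}\to0$.
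\end{enumerate}
\end{lemma}

\begin{proof}
We start with two bubbles. Let $v:=(\theta V_\zeta^p+(1-\theta)V_{\zeta'}^p)^{1/p}$ with $\theta\in[0,1]$, and write $\|v\|^p=\Lambda-g$, so that $g\geq0$. Then
\begin{equation}\label{eq:pair}
E(v)\leq\ci(1-g/\Lambda)^{3/p}\big(\theta^{p^*/p}+(1-\theta)^{p^*/p}\big)^{-3/p^*},
\end{equation}
and the inequality is strict if $0<\theta<1$. The last factor is at most $2$, with equality only for $\theta=\frac12$. By compactness modulo translations and dilations,
\begin{equation}\label{eq:gain1}
E(v)\leq2\ci-c(D)\qquad\text{if }d_{\mathbb H}(\zeta,\zeta')\leq D,
\end{equation}
with $c(D)>0$. We claim that also
\begin{equation}\label{eq:gain2}
E(v)\leq2\ci-c\,(\mu/r)^\alpha\qquad\text{if }\mathrm{Im}\,\zeta=\mathrm{Im}\,\zeta'=\mu\leq r:=|\zeta-\zeta'|.
\end{equation}
By \eqref{eq:pair} we may assume that $\frac14\leq\theta\leq\frac34$. We have $\nabla v=v^{1-p}(A+B)$ with $A:=\theta V_\zeta^{p-1}\nabla V_\zeta$ and $B:=(1-\theta)V_{\zeta'}^{p-1}\nabla V_{\zeta'}$. On the ball of radius $r/10$ around the midpoint of the two centers, $A$ and $B$ have comparable lengths and $A\cdot B\leq0$. There, $|A+B|\leq(1-c)(|A|+|B|)$. So, by H\"older's inequality, $g$ is at least a constant times the integral of $|\nabla V_\zeta|^p$ over this ball, which is of order $(\mu/r)^\alpha$. This proves \eqref{eq:gain2}.

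Next we estimate the effect of $\psi_s$. It only matters when $s>1$, and then all $\zeta_j$ lie on the boundary of the rectangle. On the support of $1-\psi$ we have $|\nabla V_\zeta|^p\leq CV_\zeta^p\leq Ce(\zeta)$, where
$$e(z+\ii\lambda):=\lambda^\alpha(1+\lambda+|z|)^{-\alpha p}.$$
On the base of the rectangle $e\leq\mu^\alpha$, and on its other sides $e\leq L^{p-3}$. So, for small $\mu$,
\begin{equation}\label{eq:cut}
E(\psi_sv)\leq E(v)+C\max\{e(\zeta),e(\zeta')\}.
\end{equation}

$(a)$: For $s\leq1$ this follows from \eqref{eq:sub}. Let $s>1$. Divide the base into at most $2L/r_0+1$ segments of Euclidean length at most $r_0$. Divide the other sides into $O(|\log\mu|)$ arcs of hyperbolic length at most $1$. In each piece, group the $\zeta_j$ in pairs, leaving at most one alone. If $r_0$ is a small constant and $\mu$ is small, \eqref{eq:gain1}, \eqref{eq:gain2} and \eqref{eq:cut} give $E(\psi_sv)\leq2\ci$ for every pair. A single bubble contributes at most $\ci+Ce(\zeta_j)$. By \eqref{eq:sub},
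$$E(b_\mu(a))\leq m\ci+C\big(L\mu^\alpha+|\log\mu|L^{p-3}\big),$$
and the last term tends to $0$. We fix $\mu_0$ accordingly, and so small that the boundary of the rectangle is at hyperbolic distance greater than $2$ from $\ii$.

$(b)$: For $\mu=\mu_0$ the $\zeta_j$ lie in a fixed compact set. Hence $\|b_{\mu_0}(a)\|^p\leq\sum\theta_j\|\psi_sV_{\zeta_j}\|^p\leq C$, and $b_{\mu_0}(a)\geq c>0$ on $\{|y|<\frac12\}$.

$(c)$: Removing $\psi_s$ changes $J$, and the function in $L^{p^*}$, by $o(1)$. By \eqref{eq:sub}, $J(\tau\theta_j^{1/p}V_{\zeta_j})\to\ci$ for each $j$, so $\tau\theta_j^{1/p}\to1$. By \eqref{eq:sub} and \eqref{eq:gain1}, the mutual distances diverge. Then $|\min\{V_{\zeta_j},V_{\zeta_l}\}|_{p^*}\to0$ for $j\neq l$. Since $(\sum V_{\zeta_j}^p)^{1/p}$ lies between $\max V_{\zeta_j}$ and $\sum V_{\zeta_j}$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
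Fix an integer $M$ with $M\ci\geq C_0+\ci$. It suffices to show that, for large $k$, $I$ has a critical point $u_k$ in
$$\mathcal W:=\{u\in X_k:d(u)\leq2\delta,\ \Phi(u)\leq(M+1)\ci\}.$$
Indeed, by Theorem \ref{thm:confine} it solves \eqref{prob}, and $J(u_k)/k\to\ci$ by Lemma \ref{lem:wall}. Nontrivial solutions of one sign have energy $\ci$, so $u_k$ changes sign.

Suppose that $\mathcal W$ contains no critical point. The constants $\lambda_0,\tau_0,t_0$ below do not depend on $k$. We fix $k$ large in terms of them and of $M$, and then we choose $\eta,\eps,\mu_1,\lambda_1$, in this order. Homology is singular, with rational coefficients.

\medskip
\textsc{Step 1.} \emph{The flow.}

Take a locally Lipschitz vector field $\mathcal V$ on $X_k$ with $\|\mathcal V\|\leq1$ and $I'(u)\mathcal V(u)\geq0$ everywhere, and with $I'(u)\mathcal V(u)\geq\frac12\|I'(u)\|$ on $\mathcal W$. Let $\varphi_t$ be the flow of $-\mathcal V$. Define
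$$Y:=\{\Phi\leq0\}\cup\{\varphi_t(u):t\geq0,\ d(u)\leq\delta,\ \Phi(u)\leq(M+1)\ci\}$$
and $Y^a:=Y\cap\{\Phi<a\}$. These sets are positively invariant.

We claim that $Y\cap\{\Phi>0\}\subset\mathcal W$ if $k$ is large. By Lemma \ref{lem:wall}, $\|I'\|\geq1$ on $\mathcal W\cap\{d\geq\delta\}$. By symmetry, $|d(u)-d(v)|\leq Ck^{-1/p^*}\|u-v\|$. So a trajectory needs time at least $c\delta k^{1/p^*}$ to go from $d=\delta$ to $d=2\delta$. During this time $\Phi$ drops by more than $(M+1)\ci$, and the claim follows.

Theorem \ref{thm:profile} now has two consequences.
\begin{itemize}
\item[(D1)] If $[a,a']\subset(0,(M+1)\ci)$ contains no multiple of $\ci$, then $\|I'\|$ is bounded away from $0$ on $Y\cap\{a\leq\Phi\leq a'\}$. Hence $Y^a\hookrightarrow Y^{a'}$ is a homotopy equivalence.
\item[(D2)] For every $\eta>0$ there is $\sigma>0$ such that $\|I'\|\geq\sigma$ on $Y\cap\{|\Phi-m\ci|\leq\ci/2\}\smallsetminus K_{m,\eta}$, for $1\leq m\leq M$.
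\end{itemize}

Let $m\leq M$. As $\eta\to0$, any two $2\eta$-admissible sets of $m$ points for the same function become arbitrarily close in $d_{\mathbb H}$, after relabelling. This is seen by rescaling around each bubble and taking weak limits. Note also that $|\zeta_j-\zeta_l|\geq c\,\mathrm{Im}\,\zeta_j$ for distinct points of an admissible set. So we may fix $\eta$ such that Lemma \ref{lem:lower} holds with $2\eta$, and such that for any two of these sets:
\begin{itemize}
\item corresponding points are at hyperbolic distance less than $1$;
\item the arguments of their discriminants $\prod_{j<l}(\zeta_j-\zeta_l)^2$ differ by less than $\pi/4$.
\end{itemize}

Put $t_*:=S^{1/p}\eta$. Within time $t_*$ the flow moves a point by at most $\eta$ in $L^{p^*}$. Let $\eps<\min\{\sigma t_*,\ci\}/4$, and set
$$A_m:=Y^{m\ci-\eps},\qquad N_m:=Y\cap K_{m,2\eta}.$$
By (D2), a trajectory starting in $Y^{m\ci+\eps}$ enters $A_m$ or meets $K_{m,\eta}$ within time $t_*$. Therefore,
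\begin{equation}\label{eq:deform}
\begin{gathered}
\varphi_{t_*}(Y^{m\ci+\eps})\subset A_m\cup N_m,\\
\varphi_t\big(A_m\cup(Y\cap K_{m,\eta})\big)\subset A_m\cup N_m\quad\text{for }0\leq t\leq t_*.
\end{gathered}
\end{equation}

\medskip
\textsc{Step 2.} \emph{The test maps.}

Fix $\lambda_0\leq\lambda_*$ small in terms of $\delta$. Fix $\tau_0,t_0>2$ such that $J(\tau_0b_\mu(a))\leq0$ and $I(-t_0F_\lambda)\leq0$ for all $a\in\C^M$, $\mu\leq\mu_0$ and $\lambda\leq\lambda_0$. This is possible because $\|b_\mu(a)\|\leq C$ and, as some $\theta_j\geq1/M$, $|b_\mu(a)|_{p^*}\geq cM^{-1/p}$.

Given $\lambda_1<\lambda_0$, let $\lambda(s)$ equal $\lambda_1$ for $s\leq2$ and increase affinely to $\lambda_0$ at $s=3$. For $1\leq m\leq M$ define
$$D_m:=\{a\in\C^m:s(a)\leq3\}\times[0,\tau_0]\times[0,t_0],\qquad\Gamma_\mu(a,\tau,t):=\tau b_\mu(a)-tF_{\lambda(s(a))}.$$
The function $s$ is homogeneous under the dilations $a_j\mapsto r^ja_j$. So $D_m$ is a cell of dimension $2m+2$, and $D_{m-1}=D_m\cap\{a_m=0\}$.

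For $s\geq2$ the two terms of $\Gamma_\mu$ have disjoint supports. For $s\leq2$ the second one concentrates as $\lambda_1\to0$, while the first stays in a compact subset of $X_k$ if $\mu\in[\mu_1,\mu_0]$. So, given $\mu_1>0$, we may take $\lambda_1$ so small that
\begin{equation}\label{eq:split}
\Phi(\Gamma_\mu(a,\tau,t))\leq J(\tau b_\mu(a))+\big(I(-tF_{\lambda(s)})-k\ci\big)+\tfrac\eps2\quad\text{for }\mu\in[\mu_1,\mu_0].
\end{equation}
The term in parentheses is at most $-kc_1\lambda(s)^\alpha$, by Lemma \ref{lem:ring}. Hence $\Phi\circ\Gamma_\mu<(m+\frac12)\ci$ on $D_m$. If $\tau\in\{0,\tau_0\}$, then $\Phi\circ\Gamma_\mu\leq\eps/2$. If $t\in\{0,t_0\}$ or $s=3$, then $\Phi\circ\Gamma_\mu<0$ for large $k$.

If $\Phi\circ\Gamma_\mu>0$ at some point, then $I(-tF_{\lambda(s)})/k\geq\ci-(M+1)\ci/k$ there. This forces $t$ to be close to $1$, as $\lambda_0$ is small and $k$ is large. Also, $|\tau b_\mu(a)|_{L^{p^*}(\Omega)}\leq Ck^{-1/p^*}$. So $d(\Gamma_\mu(a,\tau,t))\leq\delta$. We have shown that
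$$\Gamma_\mu:(D_m,\partial D_m)\to(Y^{(m+\frac12)\ci},Y^{\ci/2}),\qquad\mu\in[\mu_1,\mu_0],$$
is a homotopy of maps of pairs. For $\mu=\mu_0$, Lemma \ref{lem:test}$(b)$ and the choice of $M$ give $\Gamma_{\mu_0}(D_M)\subset Y^{(M-\frac12)\ci}$. Writing $\Gamma:=\Gamma_{\mu_1}$, we conclude that
\begin{equation}\label{eq:trivial}
\Gamma_*[D_M]=0\quad\text{in }H_{2M+2}(Y^{(M+\frac12)\ci},Y^{(M-\frac12)\ci}).
\end{equation}

We take $\mu_1$ so small that $\omega(\mu_1)<\eps/2$. Then $\Gamma(D_m)\subset Y^{m\ci+\eps}$. By \eqref{eq:split}, Lemma \ref{lem:test}$(c)$ and Lemma \ref{lem:ring}, if $\eps$ and $\mu_1$ are small enough we also have:
\begin{equation}\label{eq:cover}
\Phi(\Gamma(a,\tau,t))\geq m\ci-\eps\ \Longrightarrow\ \{\zeta_1,\dots,\zeta_m\}\text{ is $\eta$-admissible for }\Gamma(a,\tau,t).
\end{equation}
Here we used that $I(-tF_\lambda)\to k\ci$ forces $\lambda\to0$ and $t\to1$.

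We will prove by induction that, for $1\leq m\leq M$,
\begin{equation}\label{eq:nontrivial}
\Gamma_*[D_m]\neq0\quad\text{in }H_{2m+2}(Y^{(m+\frac12)\ci},Y^{(m-\frac12)\ci}).
\end{equation}
This contradicts \eqref{eq:trivial}. By (D1), \eqref{eq:deform} and \eqref{eq:cover}, it suffices to show that the class
$$x_m:=\Gamma_*[D_m]\in H_{2m+2}(A_m\cup N_m,A_m)\cong H_{2m+2}(N_m,N_m\cap A_m)$$
is not zero.

Let $A':=D_m\cap\Gamma^{-1}(A_m)$. Let $N'$ be the set of interior points of $D_m$, with $a_m\neq0$ if $m\geq2$, at which $\{\zeta_1,\dots,\zeta_m\}$ is $\eta$-admissible for $\Gamma(a,\tau,t)$. The set $A'$ contains $\partial D_m$, and it contains $D_{m-1}$ if $m\geq2$. By \eqref{eq:cover}, the open sets $A'$ and $N'$ cover $D_m$. So $x_m$ is the image under $\Gamma$ of the fundamental class in $H_{2m+2}(N',N'\cap A')$.

\medskip
\textsc{Step 3.} \emph{The case $m=1$.}

Admissibility is an open condition and hyperbolic discs are convex. So a partition of unity gives a continuous map $\zeta:N_1\to\mathbb H$ such that $\zeta(u)$ is within hyperbolic distance $1$ of every $2\eta$-admissible point for $u$. Define
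$$\Psi(u):=\Big(\zeta(u)-\ii,\ \int(u^+)^{p^*}-\Lambda,\ \int\chi(u^-)^{p^*}-k\Lambda\Big)\in\R^4.$$
By Lemma \ref{lem:lower}, $\Psi$ does not vanish on $N_1\cap A_1$. Hence $\Psi_*x_1\in H_4(\R^4,\R^4\smallsetminus\{0\})$ is given by the degree $\deg(\Psi\circ\Gamma,N',0)$.

The map $a\mapsto\zeta_1$ is a homeomorphism from $\{s\leq1\}$ onto the rectangle. On $\{s\leq1\}$, the last two components of $\Psi\circ\Gamma$ converge uniformly to $(\tau^{p^*}-1)\Lambda$ and $(t^{p^*}-1)k\Lambda$ as $\lambda_1\to0$. Consider the box
$$\{d_{\mathbb H}(\zeta_1,\ii)\leq2,\ |\tau-1|\leq\eta',\ |t-1|\leq\eta'\},$$
with $\eta'$ small in terms of $\eta$ and $k$. If $\lambda_1$ is small, this box lies in $N'$ and contains all the zeros of $\Psi\circ\Gamma$. Moreover, the linear homotopy from $\Psi\circ\Gamma$ to $(\zeta_1-\ii,\tau-1,t-1)$ has no zero on its boundary. So the degree is $\pm1$, and $x_1\neq0$.

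\medskip
\textsc{Step 4.} \emph{The inductive step.}

Let $m\geq2$. Averaging the normalized discriminants of admissible sets with a partition of unity, and normalizing again, we get a continuous map $\Theta:N_m\to\mathbb S^1$. It is within angle $\pi/4$ of the discriminant of every $2\eta$-admissible set. Let $\vartheta\in H^1(N_m)$ be its class.

On $N'$ the $\omega_j$ are distinct and $\zeta_j-\ii$ is a positive multiple of $\omega_j$. Moving each $\zeta_j-\ii$ radially to $\omega_j$ keeps these points distinct. So $\Theta\circ\Gamma$ is homotopic on $N'$, as a map into $\C\smallsetminus\{0\}$, to
$$\prod_{j<l}(\omega_j-\omega_l)^2=\pm\Big(\frac{a_m}{|a_m|}\Big)^{m-1}\prod_{j<l}|\omega_j-\omega_l|^2.$$
Thus $\Gamma^*\vartheta$ is $m-1$ times the restriction to $N'$ of the class of $a_m/|a_m|$. The latter is defined on all of $D_m\smallsetminus(\partial D_m\cup D_{m-1})$, where it is Poincar\'e dual to the hypersurface $\{a_m>0\}$. By naturality of the cap product,
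$$\vartheta\cap x_m=\pm(m-1)\,\Gamma_*[\Delta]\quad\text{in }H_{2m+1}(A_m\cup N_m,A_m),$$
where $\Delta$ is the cell $D_m\cap\{a_m\in[0,\infty)\}$. Modulo $\partial D_m$, the boundary of $\Delta$ is $\pm D_{m-1}$. Applying the connecting homomorphism of the triple $(A_m\cup N_m,A_m,Y^{\ci/2})$, we get
$$\partial(\vartheta\cap x_m)=\pm(m-1)\,\Gamma_*[D_{m-1}]\quad\text{in }H_{2m}(A_m,Y^{\ci/2}).$$
By (D1), this group is $H_{2m}(Y^{(m-\frac12)\ci},Y^{\ci/2})$. The class $\Gamma_*[D_{m-1}]$ is not zero in it, by \eqref{eq:nontrivial} for $m-1$. Hence $x_m\neq0$. This proves \eqref{eq:nontrivial} and the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statement $(a)$ follows from Theorem \ref{thm:plane} and the classification of positive solutions. For $N=3$, statement $(b)$ follows from Theorem \ref{thm:existence}, since sign-changing solutions are nonradial \cite{fmw}.

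Let $N\geq4$. We use the following result \cite[Theorem 3.1]{cl}. Let $\mathcal G\subset O(N)$ be a closed subgroup, each of whose orbits is a point or has positive dimension. Let $\phi:\mathcal G\to\{1,-1\}$ be a continuous surjective homomorphism whose kernel contains the isotropy group of some point. Then \eqref{prob} has a nontrivial solution with $u(gx)=\phi(g)u(x)$ for all $g\in\mathcal G$.

Write $x=(z_1,z_2,y)\in\C^2\times\R^{N-4}$. Let $\mathcal G\cong\mathbb S^1\times\mathbb Z_{2k}$ be generated by the maps $x\mapsto(e^{\ii\theta}z_1,e^{\ii\theta}z_2,y)$, on which $\phi:=1$, and the map $x\mapsto(e^{\ii\pi/k}z_1,z_2,y)$, on which $\phi:=-1$. The hypotheses are satisfied, and we get a nonradial sign-changing solution $u_k$. Poincar\'e's inequality on the circles in the variable $z_1$ gives
\begin{equation}\label{eq:hardy}
\int\frac{|u_k|^p}{|z_1|^p}\leq\frac C{k^p}\|u_k\|^p.
\end{equation}
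Suppose that a subsequence of $\|u_k\|^p=NJ(u_k)$ is bounded. As $|u_k|_{p^*}^{p^*}\geq\Lambda$, (F4) yields a nonzero profile. The distance from its center to $\{z_1=z_2=0\}$ is bounded relative to its scale; otherwise the circle action would produce arbitrarily many profiles with the same norm. So we may take the center in that subspace. Then \eqref{eq:hardy} is invariant under the rescaling, and it shows that the profile is $0$. This contradiction proves that $J(u_k)\to\infty$.
\end{proof}

\appendix

\section{Appendix}

We have used the comparison and strong maximum principles for $\Delta_p$, and the following known results.

\begin{itemize}
\item[(F1)] (Moser iteration and \cite{se,db,to}.) If $u\in W^{1,p}_{\mathrm{loc}}$ and $|\Delta_pu|\leq2|u|^{p^*-1}$, then $u\in\mathcal C^1$. There is $\eps_0>0$ such that $\sup_{B_r}|u|\leq Cr^{-\gamma}|u|_{L^{p^*}(B_{2r})}$ whenever the last norm is at most $\eps_0$. This bound also holds for nonnegative subsolutions. Families for which $u$ and $\Delta_pu$ are locally uniformly bounded are precompact in $\mathcal C^1_{\mathrm{loc}}$. If $w\geq0$ and $|\Delta_pw|\leq w^{p-1}+\eps^{p-1}$ in $B_{2r}$, with $r\leq1$, then $\sup_{B_r}w\leq C(\inf_{B_r}w+\eps)$.

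\item[(F2)] (\cite{dms}.) If $u\in\mathcal C^1$ and $-\Delta_pu=g\in L^\infty_{\mathrm{loc}}$, then, in the sense of distributions,
$$\mathrm{div}\big(|\nabla u|^{p-2}\nabla u\otimes\nabla u-\tfrac1p|\nabla u|^p\,\mathrm{Id}\big)=-g\nabla u.$$

\item[(F3)] (\cite{bm}.) Let $u_n\rightharpoonup u$ in $W^{1,p}_{\mathrm{loc}}$. Suppose that $\Delta_pu_n$ is the sum of a sequence bounded in $L^1_{\mathrm{loc}}$ and one that tends to $0$ in $W^{-1,p/(p-1)}_{\mathrm{loc}}$. Then $\nabla u_n\to\nabla u$ a.e. along a subsequence. In particular, $\Delta_pu_n\to\Delta_pu$ in the sense of distributions.

\item[(F4)] (\cite{so}.) Let $(u_n)$ be bounded in $D^{1,p}(\R^N)$. Along a subsequence, there are at most countably many nonzero \emph{profiles} $W_j$, with centers $\xi_n^j$ and scales $\lambda_n^j$, such that
$$(\lambda_n^j)^\gamma u_n(\xi_n^j+\lambda_n^j\,\cdot)\rightharpoonup W_j,\qquad\sum_j\|W_j\|^p\leq\limsup\|u_n\|^p.$$
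For $j\neq l$, the distance between $(\xi_n^j,\lambda_n^j)$ and $(\xi_n^l,\lambda_n^l)$ in the hyperbolic space $\R^N\times(0,\infty)$ diverges. Moreover,
$$u_n-\sum_j(\lambda_n^j)^{-\gamma}W_j\big((\,\cdot-\xi_n^j)/\lambda_n^j\big)\to0\quad\text{in }L^{p^*}(\R^N).$$

\item[(F5)] (\cite{se} and \cite[Theorem 1.1]{kv}.) Let $g$ be $p$-harmonic, nonnegative and unbounded in a punctured neighborhood of $0$. Then $g=A|x|^{-\alpha}+b$, where $A>0$, $b$ is bounded near $0$, and $\nabla b=o(|x|^{-\alpha-1})$.

\item[(F6)] (\cite{sz}.) If $1<p<2$ and $p<q<\frac{2p}{2-p}$, the equation $-\Delta_pv=v^{q-1}$ has no nontrivial nonnegative solution in $\R^2$.
\end{itemize}

The use of the Pohozaev identity at a pole comes from the analysis of isolated simple blow-up points; see \cite{yl} for $p=2$, and \cite{qz} for the $p$-Laplacian. We prove the version needed above, with $\mathcal P$ as in \eqref{eq:P0}.

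\begin{lemma}\label{lem:pole}
Let $g$ be $p$-harmonic in a connected open set $O\subset\R^3\smallsetminus\{0\}$ which contains a punctured neighborhood of $0$, and let $g=A|x|^{-\alpha}+b$ be as in \emph{(F5)}. If $\mathcal P(g,r)=0$ for small $r$ and $b$ does not change sign in $O$, then $b\equiv0$.
\end{lemma}

\begin{proof}
The function $b$ is the difference of two $p$-harmonic functions. By (F5) and (F1), on small dyadic annuli it solves, after rescaling, a uniformly elliptic linear equation in divergence form with uniformly H\"older continuous coefficients. As $b$ is bounded, Schauder estimates give $|\nabla b|\leq C/|x|$ near $0$.

Let $\bar b(r)$ be the mean of $b$ on $\partial B_r$. We expand $\mathcal P$ around $A|x|^{-\alpha}$, at which it vanishes. The tangential derivatives of $b$ contribute only to second order, and we obtain
$$0=\mathcal P(g,r)=-4\pi\,\frac{p-1}p\,(\alpha A)^{p-1}\big(\alpha\bar b(r)+r\bar b'(r)\big)+O(r^\alpha).$$
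So $(r^\alpha\bar b)'=O(r^{2\alpha-1})$, and $\bar b(r)\to0$ as $r\to0$.

Suppose that $b\not\equiv0$. At a zero of $b$ we have $\nabla g=\nabla(A|x|^{-\alpha})\neq0$, so the linear strong maximum principle applies nearby. As $O$ is connected, $b$ has no zeros. Say that $b\geq\eps>0$ on a small sphere; the case $b\leq-\eps$ is analogous. Comparing $g$ with $A'|x|^{-\alpha}+\eps$ and letting $A'\uparrow A$, we get $b\geq\eps$ inside this sphere. This contradicts $\bar b(r)\to0$.
\end{proof}

\end{document}
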